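\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,array}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{stheorem}[equation]{Theorem}
\newtheorem{slemma}[equation]{Lemma}
\newtheorem{scorollary}[equation]{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\AAA}{\mathscr A}
\newcommand{\DDD}{\mathscr D}
\newcommand{\FFF}{\mathscr F}
\newcommand{\VVV}{\mathscr V}
\newcommand{\WWW}{\mathscr W}
\newcommand{\bt}{\mathbf t}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}
\title[Degree of irrationality of Fano hypersurfaces]{Degree of irrationality of quartics\\ and other Fano threefold hypersurfaces}
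\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth quartic threefold has degree of irrationality $3$, and that the same holds in seven families of weighted Fano hypersurfaces. This confirms a conjecture of Cheltsov and Park.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{degree of irrationality} $\irr(X)$ of a complex variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$ \cite{MH}. It can be arbitrarily large for Fano varieties of high dimension \cite{CS}. For a smooth quartic threefold it is at least $2$ by the theorem of Iskovskikh and Manin \cite{IM}, and projection from a point shows that it is at most $3$.

Quartics form the first of the $95$ families of quasismooth terminal Fano hypersurfaces
\[
X_d\subset\PP(1,a_2,a_3,a_4,a_5),\qquad d=a_2+a_3+a_4+a_5.
\]
All these threefolds are birationally rigid \cite{CPR}, \cite{CP17}. Cheltsov and Park \cite{CP} proved that $\irr(X_d)\in\{2,3\}$, that the value is always $2$ in $87$ families, and that it is $3$ for a \emph{general} member of the other eight. They conjectured that generality is not needed. We prove this conjecture.

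\begin{theorem}\label{thm:main}
Let $X$ be any quasismooth hypersurface in one of the following families \textup(numbered as in \cite{CPR}\textup):
\[
\begin{array}{rl@{\qquad}rl}
1:&X_4\subset\PP^4, & 49:&X_{21}\subset\PP(1,3,5,6,7),\\
19:&X_{12}\subset\PP(1,2,3,3,4), & 59:&X_{24}\subset\PP(1,3,6,7,8),\\
28:&X_{15}\subset\PP(1,3,3,4,5), & 66:&X_{27}\subset\PP(1,5,6,7,9),\\
39:&X_{18}\subset\PP(1,3,4,5,6), & 84:&X_{36}\subset\PP(1,7,8,9,12).
\end{array}
\]
Then $X/\tau$ is not rational for any involution $\tau$ of $X$, and $\irr(X)=3$.
\end{theorem}

Together with \cite{CP}, this determines $\irr(X)$ for every quasismooth member of the $95$ families. It also shows that quartics are exactly the smooth Fano threefolds with $\irr(X)>2$.

In the eight families all birational self-maps are biregular \cite{IM}, \cite{CP17}. So the second assertion of the theorem follows from the first. A general member has no involutions, and this is the argument of \cite{CP}. For a special member the quotient $X/\tau$ is usually a Fano threefold with non-terminal singularities. Its non-rationality was left open in \cite{CP} even for quartics.

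Our obstruction to rationality comes from the quantum connection. The method is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} and rests on Iritani's blowup formula \cite{Ir}; for the use of formal exponents see also \cite{Cai}. We produce the obstruction from a hypergeometric series of the type introduced in \cite{GKZ} and \cite{BH}. Such a series only sees divisors that come from a toric variety, while a resolution of $X/\tau$ may have others. For this reason we present $X/\tau$ as a complete intersection in a larger torus, in which its singular points are separated.

\section{Preliminaries}
\subsection{Notation}
\begin{itemize}
\item $\Bbbk$ denotes a subfield of $\CC$.
\item For a field $K$ we put $\FFF(K):=\bigcup_N K((\hbar^{1/N}))[\log\hbar]$. The \emph{order} of a nonzero element of $\FFF(K)$, or of a vector of such elements, is the least exponent of $\hbar$ occurring in it.
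\item A simplicial cone is identified with the set of its primitive generators.
\end{itemize}

\subsection{The quantum connection}
Let $Y$ be a smooth projective geometrically rationally connected threefold over $\Bbbk$. Its even cohomology is algebraic, so the Galois group of $\Bbbk$ acts on it. This action preserves Gromov--Witten invariants. Let $H(Y)\subset H^{\mathrm{ev}}(Y_\CC,\CC)$ be the invariant part. In the Novikov ring $\Lambda_Y$ we identify curve classes having the same degree on all divisors defined over $\Bbbk$.

For $\bt\in H(Y)$ let $*_\bt$ be the big quantum product on $H(Y)$. It is defined over $\Lambda_Y[[\bt]]$. Let $U$ be the operator of multiplication by the Euler field, and let $\mu$ act on classes of degree $2i$ by $i-\frac12\dim Y$. The quantum connection is flat and is given by
\[
\nabla_\alpha=\partial_\alpha+\hbar^{-1}\alpha*_\bt,\qquad
\nabla_{\hbar\partial_\hbar}=\hbar\partial_\hbar-\hbar^{-1}U+\mu .
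\]
We use the same notation for curves and points.

A \emph{formal solution} is a nonzero linear map $\varphi:H(Y)\to\FFF(K)$, where $K\supset\Lambda_Y[[\bt]]$ is a field, such that for some $u\in K$
\begin{equation}\label{eq:sol}
\hbar\partial_\hbar\varphi=\varphi\circ\bigl(\mu-\hbar^{-1}(U-u)\bigr).
\end{equation}
We call $Y$ \emph{obstructed} over $\Bbbk$ if it has a formal solution of order $<-\frac12$. This property of the pair $(U,\mu)$ is not affected by extending the field of coefficients. Over $\CC$ it is invariant under smooth projective deformations.

\begin{slemma}\label{lem:small}
For a point or a smooth curve, at any value of the parameters, all formal solutions have order $\ge-\frac12$. The space $\PP^3$ is not obstructed.
\end{slemma}
\begin{proof}
The leading coefficient of $\varphi$ annihilates the image of $U-u$, so $u$ is an eigenvalue of $U$. Suppose that it is simple, with eigenvector $v$. The operator $U$ is self-adjoint and $\mu$ is skew for the Poincar\'e pairing. Hence $(v,v)\ne0$, $(v,\mu v)=0$, and the leading term of $\varphi$ is $\hbar^\alpha P(\log\hbar)\,(v,\cdot)$. Evaluating \eqref{eq:sol} on $v$ we get $\alpha P+P'=0$, so $\alpha=0$. This covers a point, $\PP^3$, and $\PP^1$ with nonzero quantum parameter.

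In the remaining cases $U-u$ is a multiple of the cup product with the class $\mathrm{pt}$ of a point on the curve. Then $\varphi(\mathrm{pt})=c\hbar^{1/2}$ and $\varphi(1)=\hbar^{-1/2}(c'+c''\log\hbar)$.
\end{proof}

\subsection{Blowups}
\begin{stheorem}[{\cite[Th.~1.1 and \S5]{Ir}}]\label{thm:blowup}
Let $\tilde Y$ be the blowup of a smooth complex projective variety $Y$ along a smooth center $Z$ of codimension $c$. After an extension of Novikov rings, which is injective for $Y$ and $\tilde Y$, there is an invertible formal change of parameters
\[
H^*(\tilde Y)\longrightarrow H^*(Y)\oplus H^*(Z)^{\oplus(c-1)}
\]
under which the quantum connection of $\tilde Y$ is isomorphic to the direct sum of those of $Y$ and of $c-1$ copies of $Z$. The isomorphism and its inverse are regular at $\hbar=0$. The change of parameters and the isomorphism preserve parity. They are determined by the genus zero invariants of $Y$ and $Z$ and the classical cohomological data of the blowup.
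\end{stheorem}

\begin{scorollary}[cf. \cite{KKPY}]\label{cor:bir}
Being obstructed is a birational invariant over $\Bbbk$. In particular, a threefold obstructed over $\CC$ is not rational.
\end{scorollary}
\begin{proof}
By weak factorization \cite{AKMW} it is enough to consider a blowup with smooth center defined over $\Bbbk$. By its last assertion, the decomposition in Theorem~\ref{thm:blowup} commutes with the Galois action. Restrict it to invariant even parameters and take invariant even vectors. By Lemma~\ref{lem:small} a solution of order $<-\frac12$ cannot come from the center.
\end{proof}

\subsection{The mirror theorem}\label{ss:mirror}
Let $T$ be a smooth projective toric variety with invariant divisors $D_\rho$. Let $i:Y\hookrightarrow T$ be a smooth complete intersection of nef divisors $L_1,\dots,L_r$. Let $\Lambda=\CC[[q]]$ be the ring of formal series in $q^\beta$, where $\beta$ runs through effective curve classes of $T$. We specialize the Novikov variable of a curve of class $\beta$ to $(-1)^{\sum L_j\cdot\beta}q^\beta$.

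For $p\in H^2(T)$ put $\delta_pq^\beta=(p\cdot\beta)q^\beta$ and $\theta_p=\hbar\delta_p$. Let $\DDD$ be the ring of operators $\sum q^\beta P_\beta(\hbar,\theta)$ with polynomial $P_\beta$. For a divisor $D$ put
\[
[D]_\beta:=\frac{\prod_{k\le0}(D+k\hbar)}{\prod_{k\le D\cdot\beta}(D+k\hbar)},\qquad
I_Y:=i^*\Bigl(E\sum_\beta q^\beta\prod_\rho[D_\rho]_\beta\prod_j\prod_{k=1}^{L_j\cdot\beta}(-L_j-k\hbar)\Bigr).
\]
Here $E$ is the usual exponential factor, $\theta_pE=pE$. Cohomology is graded by complex degree, $\deg\hbar=1$, and $\deg q^\beta=c_1\cdot\beta$, where $c_1=\sum D_\rho-\sum L_j$.

\begin{stheorem}[\cite{CG}, \cite{CCIT}]\label{thm:mirror}
The series $I_Y$ lies on the Givental cone of $Y$ \textup(in the usual normalization\textup). Thus there are unique homogeneous elements $\bt(q)\in H^{\mathrm{ev}}(Y)[[q]]$ and $\zeta\in H^{\mathrm{ev}}(Y)[\hbar][[q]]$, of degrees $1$ and $0$, with $\bt(0)=0$ and $\zeta|_{q=0}=1$, such that the inverse fundamental solution at $\bt(q)$ takes $\zeta$ to $I_Y$.
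\end{stheorem}

Let $\theta_p$ act by $\hbar\nabla_{\delta_p}$, where the connection is pulled back by $\bt(q)$. Then $\zeta$ and $I_Y$ have the same annihilator in $\DDD$.

\section{Complete intersections in a torus}
\subsection{}\label{ss:cone}
Here we give a combinatorial condition for a threefold to be obstructed. Let $M$ be the character lattice of a torus of dimension $r+3$, and let $\AAA_1,\dots,\AAA_r\subset M$ be finite sets. Consider $r$ Laurent polynomials with these supports and with algebraically independent coefficients. Let $\Bbbk$ be the field generated by the coefficients over $\overline\QQ$, and let $Y^\circ$ be the common zero locus.

Put $\tilde M=M\oplus\ZZ^r$, and let $\varepsilon_j$ be the basis of $\ZZ^r$. The elements $(m,\varepsilon_j)$ with $m\in\AAA_j$ are called \emph{vertices}. We regard elements of $\tilde M$ as linear functions on the dual lattice $\tilde N$. Let $C\subset\tilde N_\RR$ be the cone on which all vertices are non-negative. We assume that $C$ contains no line. Let $e_j\in C$ be the vectors dual to $\varepsilon_j$ and put $e=\sum e_j$. Every vertex has value $1$ on $e$.

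For $a\in C$ define
\[
\nu(a):=\max\Bigl\{\sum c_v \Bigm| a=\sum c_vv,\ \ c_v\ge0,\ \ 0\ne v\in C\cap\tilde N\Bigr\}.
\]
This function is concave and piecewise linear. We call a simplicial fan $\Sigma$ with support $C$ \emph{admissible} if it carries a strictly convex piecewise linear function, $\nu$ is linear on its cones, and $\nu=1$ on its generators.

Let $\sigma\in\Sigma$ be the smallest cone containing $e$, and write $e=\sum_{v\in\sigma}c_vv$. Evaluating the vertices, we see that $0<c_v\le1$. Since $e$ is interior to $C$, the orbit closure $V(\sigma)$ is a projective simplicial toric variety. Its cohomology ring $R$ is generated by classes $\xi_v$, one for each generator of $\Sigma$. The relations are $\sum p(v)\xi_v=0$ for $p\in\tilde M$, and $\prod_{v\in S}\xi_v=0$ whenever $S\cup\sigma\notin\Sigma$. If $v\notin\sigma$ and $\sigma\cup\{v\}\in\Sigma$, then $\xi_v$ is a positive multiple of a toric prime divisor.

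\begin{theorem}\label{thm:toric}
Assume that $Y^\circ$ is geometrically irreducible and its smooth projective models are geometrically rationally connected. Assume also that $\nu(e)<r+1$, and that for some admissible fan
\[
\prod_{v\in\sigma,\ c_v=1}\xi_v\ne0\quad\text{in }R.
\]
Then these models are obstructed over $\Bbbk$.
\end{theorem}

Choose a smooth projective toric variety $T$ on which each $\AAA_j$ defines a base point free system with class $L_j$. The closure $Y\subset T$ of $Y^\circ$ is a smooth complete intersection transversal to the orbits. By Corollary~\ref{cor:bir} it is enough to treat $Y$.

\begin{slemma}\label{lem:gen}
The ring $H(Y)$ is generated by restrictions of toric divisors.
\end{slemma}
\begin{proof}
Let $O\subset T$ be an orbit. The pairs consisting of a point of $O$ and a system of equations vanishing at it form a vector bundle over $O$. The variety $Y\cap O$ is the generic fiber of the projection of this bundle to the space of coefficients. So it is empty, or irreducible over $\Bbbk$ with trivial class group. Hence $\Pic(Y)$ is generated by the divisors $D_\rho\cap Y$. The hard Lefschetz theorem gives the remaining degrees.
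\end{proof}

Let $\VVV\subset\tilde N$ be the set of rays of the total space of $\bigoplus\mathscr O_T(-L_j)$. It consists of lifts of the rays of $T$ and of the vectors $e_j$. The corresponding divisor classes $D_v$ are $D_\rho$ and $-L_j$. The fan of this total space is smooth and has support $C$. So $\VVV$ generates the monoid $C\cap\tilde N$, and therefore contains the generators of $\Sigma$. We put $\xi_v=0$ for the other $v\in\VVV$, and $c_v=0$ for $v\notin\sigma$.

The numbers $\beta_v=D_v\cdot\beta$ identify $\mathbb L:=H_2(T,\ZZ)$ with the lattice of relations among the elements of $\VVV$. We write $\theta_v$ for $\theta_{D_v}$.

\begin{slemma}\label{lem:series}
There are a field $K\supset\Lambda$, to which the commuting derivations $\delta_p$ extend, and an element $F\in\FFF(K)$ of order $\nu(e)-r-\frac32$ with the following properties: $F$ is killed by the annihilator of $I_Y$ in $\DDD$, and $(\hbar\partial_\hbar+\delta_{c_1})F=-\frac32F$.
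\end{slemma}

Note that $\DDD$ does act on $\FFF(K)$, because each $\theta_p$ raises the order.

\begin{proof}
Put $I=E\sum q^\beta\prod_{v\in\VVV}[D_v]_\beta$ and $\Theta=\prod_j\theta_{e_j}$. Comparing terms gives $\Theta I=(-1)^ri_*I_Y$. So $PI_Y=0$ implies $P\Theta I=0$.

Let $\beta$ be a primitive relation of $T$ \cite{Ba}. It is effective, $\beta_v=1$ on the primitive collection, and $\beta_v\le0$ for all other $v\in\VVV$. The operator
\[
\square_\beta=\prod_{\beta_v>0}\theta_v-q^\beta\prod_{\beta_v<0}\ \prod_{k=0}^{-\beta_v-1}(\theta_v-k\hbar)
\]
kills $I$. At $q=0$ these operators generate the Stanley--Reisner ideal of $T$. Choose monomials in $\theta$ that give a basis of $H^*(T)$. By successive approximation in $q$, every element of $\DDD$ is congruent modulo $\sum\DDD\,\square_\beta$ to a $\CC[\hbar][[q]]$-combination of these monomials. Their values on $I$ are linearly independent, as one sees at $q=0$. Hence the $\square_\beta$ generate the annihilator of $I$.

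We now construct another solution of these operators. Let $\mathbf 1\in\ZZ^\VVV$ be the indicator vector of $\{e_1,\dots,e_r\}$. Then $\mathbf 1-c\in\mathbb L_\QQ$ and $\xi=(\xi_v)\in\mathbb L\otimes R$. Put
\[
\Phi=\sum_{\beta\in\mathbf 1-c+\mathbb L}\frac{q^{\beta+\xi}\,\hbar^{-\sum(\beta_v+\xi_v)}}{\prod_v\Gamma(1+\beta_v+\xi_v)} .
\]
The classes $\xi_v$ are nilpotent, so each term is a polynomial of bounded degree in $\log q$ and $\log\hbar$, times a monomial. The functional equation of $\Gamma$ gives $\square_\beta\Phi=0$, and clearly $(\hbar\partial_\hbar+\delta_{c_1})\Phi=0$.

For $v\notin\sigma$ the number $\beta_v$ is an integer. If it is negative, the term is divisible by $\xi_v$. So for a nonzero term there is a maximal cone $\sigma'\supset\sigma$ such that $\beta_v\ge0$ for all $v\notin\sigma'$. Since $\Sigma$ has a strictly convex function, all such $\beta$ lie in one pointed rational cone. Let $p$ be the linear function equal to $\nu$ on $\sigma'$. By concavity $p(v)\ge1$ for all $v\in\VVV$. Thus
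\[
-\sum\beta_v=\sum_{v\notin\sigma'}\beta_v\,(p(v)-1)\ge0 .
\]
Hence $\Phi\in R\otimes\FFF(K_1)$, where $K_1\supset\CC(q)$ is the fraction field of the ring of formal series supported in that cone, with $\log q$ adjoined. Divide $\operatorname{Frac}(\Lambda)\otimes_{\CC(q)}K_1$ by a maximal differential ideal. Such an ideal is prime, and we let $K$ be the fraction field of the quotient.

The terms of $\Theta\Phi$ are
\[
\frac{q^{\beta+\xi}\,\hbar^{-\sum(\gamma_v+\xi_v)}}{\prod_v\Gamma(1+\gamma_v+\xi_v)},\qquad \gamma=\beta-\mathbf 1,\qquad \sum\gamma_vv=-e .
\]
For a nonzero term choose $\sigma'$ and $p$ as above, now for $\gamma$. Then
\[
-\sum\gamma_v=p(e)+\sum_{v\notin\sigma'}\gamma_v\,(p(v)-1)\ge\nu(e).
\]
Equality holds for $\gamma=-c$. The coefficient of this term is a unit times $\prod_{c_v=1}\xi_v$, so it is not zero. Choose a linear form $\ell$ on $R$ that does not vanish on this coefficient, and take $F=\hbar^{-r-3/2}\,\ell(\Theta\Phi)$.
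\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
Put $\alpha=\nu(e)-r-\frac32<-\frac12$. By uniqueness, $\bt(q)$ and $\zeta$ take values in $H(Y)$. By Lemma~\ref{lem:gen} and Nakayama's lemma, the module $H(Y)[\hbar][[q]]$ has a basis of the form $\theta^a\zeta$, where the $\theta^a$ are monomials. By Lemma~\ref{lem:series} the rule $P\zeta\mapsto PF$ defines a map $\varphi_0$ from this module to $\FFF(K)$. It has order $\alpha$ and is horizontal in the $q$-directions.

Since $\bt(q)$ is homogeneous,
\[
\nabla_{\hbar\partial_\hbar}+\nabla_{\delta_{c_1}}=\hbar\partial_\hbar+\delta_{c_1}+\mu .
\]
This operator multiplies $\theta^a\zeta$ by $|a|-\frac32$, and $\hbar\partial_\hbar+\delta_{c_1}$ does the same to $\theta^aF$. So $\varphi_0$ is also horizontal in the $\hbar$-direction.

It remains to move from $\bt(q)$ to a generic parameter. Adjoin to $K$, as constants, the coordinates of a generic element $\mathbf b\in H(Y)$. Consider the connection at $\bt(q)+\epsilon\mathbf b$, where $\epsilon$ is a formal variable. The corresponding map $\Lambda_Y[[\bt]]\to K((\epsilon))$ is injective; for the Novikov variables this follows from Lemma~\ref{lem:gen}.

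The map $\varphi_0$ extends uniquely to a map $\varphi$ with values in $\FFF(K)[[\epsilon]]$ that is horizontal in the $\epsilon$-direction. By flatness $\varphi$ is horizontal in all directions. The elements $\theta^a\zeta$ still form a basis, so
\[
\hbar\nabla_{\partial_\epsilon}\zeta=\sum P_a(\epsilon,\hbar)\,\theta^a\zeta,\qquad P_a\in K[[\epsilon,\hbar]].
\]
Define $u\in\epsilon K[[\epsilon]]$ recursively by $\partial_\epsilon u=\sum P_a(\epsilon,0)(\delta u)^a$. Then $G:=e^{-u/\hbar}\varphi(\zeta)$ satisfies
\[
\partial_\epsilon G=\hbar^{-1}\Bigl(\sum P_a(\epsilon,\hbar)(\hbar\delta+\delta u)^a-\partial_\epsilon u\Bigr)G,\qquad G|_{\epsilon=0}=F .
\]
By the choice of $u$, the operator on the right has no pole at $\hbar=0$. So all $\epsilon$-coefficients of $G$ have order $\ge\alpha$, bounded degree in $\log\hbar$, and exponents with a common denominator. The same holds for $e^{-u/\hbar}\varphi(\theta^a\zeta)=(\hbar\delta+\delta u)^aG$. Therefore $e^{-u/\hbar}\varphi$ is a solution of \eqref{eq:sol} over $K((\epsilon))$, and its order is $\alpha$.
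\end{proof}

\section{Involutions}
In this section we list the possible involutions and replace each quotient by a deformation to which Theorem~\ref{thm:toric} can be applied.

\subsection{}\label{ss:inv}
Let $X=\{f=0\}$ and $\tau$ be as in Theorem~\ref{thm:main}. The coordinates are $x,y,z,t,w$, also written $x_1,\dots,x_5$, with weights $a_1=1,a_2,\dots,a_5$. The involution acts on the anticanonical ring. So we may assume that it multiplies each coordinate, and $f$, by $\pm1$. We call monomials \emph{even} or \emph{odd} accordingly. Let $O$ be the set of odd coordinates. Composing with $-1\in\Gm$, we may assume that $x\notin O$. For a quartic we may also assume that $|O|\le2$.

If $f$ is odd, then it lies in the ideal generated by $O$, and quasismoothness forces $|O|\ge3$. If $X$ is a quartic and $|O|=1$, then $X/\tau$ is a smooth quartic double solid, which is not rational \cite{Vo}. We leave this case aside. So for quartics $O=\{t,w\}$ and $f$ is even.

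In the other families we use that, for each $j$, a quasismooth $f$ contains a monomial $x_j^n$ or $x_j^nx_i$. Thus $f$ always contains $w^3$, and in addition:
\begin{center}
\begin{tabular}{c|l}
19 & a squarefree quartic form in $z,t$\\
28 & a squarefree quintic form in $y,z$, and $t^3y$ or $t^3z$\\
39 & $z^3w$ and $t^3y$\\
49 & $t^3y$, and $z^4x$ or $z^3t$\\
59 & $z^4$ and $t^3y$\\
66 & $z^3w$ and $t^3z$\\
84 & $z^3w$ and $t^4$
\end{tabular}
\end{center}
Comparing signs, we find that $O$ is one of the sets in Table~\ref{tab}, up to permuting coordinates of equal weight. The other columns of the table are explained in \ref{ss:lines} and in the proof of Lemma~\ref{lem:positive}.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.15}
\[
\begin{array}{c|c|c|c||c|c|c|c}
\text{No.}&O&\text{special lines}&\lambda&y&z&t&w\\\hline
1&tw&tw&1&-&-&t^2yz&w^2yz\\\hline
19&y&yw,\,zt&5&y^4x^4&z^3x^3&t^3x^3&w^2x^4\\
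&t&yw,\,zt&2&y^5x^2&z^3xy&t^2yw&w^2xz\\
&yt&yw,\,zt&6&y^4x^4&z^3x^3&t^2x^6&w^2x^4\\
&zt&yw,\,zt&5&y^4x^4&z^2yw&t^2yw&w^2x^4\\
&yzt&xw,\,yw,\,zt&5&y^4x^4&z^3xy&t^3xy&wztx^2\\
&ytw&&5&y^5x^2\cdot y^5x^2&z^3t\cdot z^3xy&t^3z\cdot t^3x^3&-\\\hline
28&z&yz&5&y^4x^3&z^4y\cdot z^4x^3&t^3y\cdot t^3x^3&-\\
&zt&yz&7&y^4x^3&z^4y\cdot z^4x^3&t^3z\cdot t^2x^7&-\\
&yzw&yz&5&y^3tx^2&z^3tx^2&t^3y\cdot t^3z&-\\
&ytw&yz&5&y^3zx^3&z^4y\cdot z^3tx^2&t^3z\cdot t^3x^3&-\\\hline
39&yt&yw&9&y^4x^6&z^3w\cdot z^4x^2&t^3y\cdot t^2x^8&w^2x^6\\\hline
49&z&yt&5&y^6x^3&z^4x\cdot z^4x&t^3y\cdot t^3x^3&-\\
&yt&&11&y^6x^3\cdot y^6x^3&z^4x\cdot z^4x&t^3y\cdot t^2x^9&-\\
&yzt&xw&10&y^6x^3\cdot y^6x^3&z^4x\cdot z^4x&t^3y\cdot t^2x^9&wyzx^6\\
&yzw&yt&11&y^5x^6&z^3t\cdot z^3x^6&t^3y\cdot t^2zx^4&-\\\hline
59&z&yz&5&y^7x^3&z^2ytx^2&t^3y\cdot t^3x^3&-\\
&yt&yz&13&y^6x^6&z^3x^6&t^3y\cdot t^2x^{10}&-\\
&yzt&xw,\,yz&12&y^6x^6&z^2x^{12}&t^3y\cdot t^2x^{10}&wztx^3\\\hline
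66&y&&11&y^4t\cdot y^4x^7&z^3w\cdot z^4x^3&t^3z\cdot t^3x^6&-\\
&ytw&&11&y^4t\cdot y^5x^2&z^3w\cdot z^3yx^4&t^3z\cdot t^3x^6&-\\\hline
84&y;\ t;\ yt&&8&y^4z\cdot y^4x^8&z^3w\cdot z^4x^4&-&-
\end{array}
\]
\caption{}\label{tab}
\end{table}

\subsection{Special lines}\label{ss:lines}
Fix $O$ as in the table. Put $\Gamma=\Gm\times\langle\tau\rangle$, and let $\AAA$ be the set of monomials with the degree and the sign of $f$.

Consider the coordinate line given by a pair of variables. Let $m_1,m_2$ be the smallest positive powers of these variables having the same degree and sign. The monomials of $\AAA$ in these two variables, if there are any, are $m_0m_1^im_2^{k-i}$ with $0\le i\le k$. We call the line \emph{special} if $k\ge2$ and the corresponding plane in $\CC^5$ is the fixed locus of a subgroup of $\Gamma$.

For quartics the only special line is $tw$. In the other families, a line involving $x$ can be fixed only by $\tau$. It is special exactly when $O=\{y,z,t\}$, and then it is $xw$. For a line not involving $x$ we need $2\operatorname{lcm}(a_i,a_j)\le d$. This leaves the lines named in the table, and $yz$, $yt$ in family 19. The last two are not fixed loci for any $O$ in the list. Computing $k$ gives the third column of the table.

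To a special line we attach a \emph{block} $b$. It consists of the set $B_b=\{m_1,m_2\}$, the monomial $m_b=m_0$, and $k$ new variables $s_j$, $j\in b$. There is one modification. In family 19 we take $B_b=\{w,y^2,x^4\}$ for the line $yw$, and this block also serves for $xw$ when that line is special.

There are at most two blocks. Two occur only in family 19 with $f$ even, and in family 59 with $O=\{y,z,t\}$. In these cases one block has $k=3$ and contains $w$ and $x^{a_5}$. We call it $W$ and denote its variables by $s_1,s_2,s_3$.

Let $\AAA_0\subset\AAA$ consist of the monomials vanishing on all special lines. Let $r-1\ge0$ be the total number of new variables. We put
\[
\AAA_j=B_b\cup\{s_j\}\quad(j\in b),\qquad
\AAA_r=\AAA_0\cup\Bigl\{m_b\prod_{j\in b}s_j\Bigm| b\text{ is a block}\Bigr\}.
\]
Let $\Gamma$ act on $s_j$, $j\in b$, as it acts on $B_b$. As in \ref{ss:cone}, these sets define a field $\Bbbk$ and a threefold $Y^\circ$ in the torus $\Gm^{r+4}/\Gamma$.

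\begin{proposition}\label{prop:model}
The threefold $Y^\circ$ is geometrically irreducible, and its smooth projective models are geometrically rationally connected. If they are obstructed over $\Bbbk$, then $X/\tau$ is not rational.
\end{proposition}
\begin{proof}
The first $r-1$ equations express each $s_j$ as a generic combination $l_j$ of the monomials of $B_b$. So $Y^\circ$ is birational to $Y'=X'/\tau$, where $X'$ is given by
\[
f'=\sum_b\kappa_b\,m_b\prod_{j\in b}l_j+\sum_{m\in\AAA_0}\kappa_m\,m .
\]
A general polynomial with support $\AAA$ can be written in this form, by factoring its restrictions to the special lines. Hence $X'$ is quasismooth. It is a log terminal Fano variety, and the first assertion follows.

Let $\tilde Y\to Y'$ be the functorial resolution \cite[Ch.~3]{Ko}. We claim that the Galois group acts trivially on $\Pic(\tilde Y_{\bar\Bbbk})\otimes\QQ$. The affine cone $\hat X$ over $X'$ is a four-dimensional isolated hypersurface singularity, so it is factorial. Thus we only have to show that each exceptional divisor is Galois invariant.

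Stratify $Y'=(\hat X\setminus0)/\Gamma$ by stabilizers. The fixed locus of a subgroup $G\subset\Gamma$ in $\hat X\setminus0$ is smooth and is cut out by a coordinate subspace. It is irreducible, unless that subspace is a plane on which $f'\ne0$. In the latter case its image in $Y'$ consists of coordinate points and of $k$ points given by values of $m_1/m_2$. Either $k\le1$, or the line is special and these points are the zeros of the $l_j$. So every component $Z$ of every stratum is defined over $\Bbbk$.

Transversally to $Z$, the variety $Y'$ is $\CC^n/G$. The Galois group acts trivially on $G\subset\Gamma(\overline\QQ)$. Two $G$-equivariant formal charts differ by an element of a connected group, and such a group cannot permute the exceptional divisors of the functorial resolution. Thus the exceptional divisors dominating $Z$ are canonically indexed by those over $0\in\CC^n/G$, and Galois conjugation respects the indexing. Every exceptional divisor dominates some $Z$. This proves the claim.

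It follows that $H(\tilde Y)$ is the whole even cohomology. So if $\tilde Y$ is obstructed over $\Bbbk$, then $\tilde Y_\CC$ is obstructed over $\CC$.

Finally, the quasismooth polynomials with support in $\AAA$ form a connected open set. The family of quotients over it is locally analytically trivial. Its functorial resolution is therefore a smooth projective family. It contains both $\tilde Y_\CC$ and a resolution of $X/\tau$. So the latter is obstructed, and Corollary~\ref{cor:bir} applies.
\end{proof}

\section{Non-rationality of the quotients}
It remains to check the combinatorial hypotheses of Theorem~\ref{thm:toric}.

\begin{proposition}\label{prop:cone}
For the sets $\AAA_1,\dots,\AAA_r$ of \ref{ss:lines}, the cone $C$ contains no line, $\nu(e)<r+1$, and $\prod_{c_v=1}\xi_v\ne0$ for a suitable admissible fan.
\end{proposition}

Introduce variables $\eta_1,\dots,\eta_{r-1}$ and $\eta=\eta_r$, on which $\Gamma$ acts by the characters inverse to those of the equations. Then $\tilde M$ is the group of $\Gamma$-invariant Laurent monomials in $x_i,s_j,\eta_j$, and the vertices are $m\eta_j$ with $m\in\AAA_j$. We denote the vertices $s_j\eta_j$ and $m_b\eta\prod_{j\in b}s_j$, regarded as functions on $\tilde N_\RR$, by $\gamma_j$ and $h_b$.

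A point $v\in\tilde N_\RR$ is a system of real weights of the variables, taken modulo the grading. We normalize it by $\min_iv(x_i)=0$, and we call it \emph{vertical} if all $v(x_i)$ vanish. Put
\[
\psi(v)=\min_{m\in\AAA}v(m),\qquad \psi_0(v)=\min_{m\in\AAA_0}v(m).
\]
For $v\in C$ we have
\begin{equation}\label{eq:eta}
-v(\eta)\le\psi_0(v),\qquad -v(\eta)\le\psi(v)+\sum\gamma_j(v).
\end{equation}
The first inequality is clear. For the second, note that $v(s_j)\le\gamma_j(v)+v(m)$ for $j\in b$ and $m\in B_b$. Every monomial of $\AAA\setminus\AAA_0$ is $m_b$ times a product of $k$ elements of some $B_b$. Now use $h_b(v)\ge0$.

Let $x_*$ be an odd coordinate of the least weight. Consider the five monomials
\[
\begin{array}{llll}
1,& x_i\ (x_i\notin O),& x_*x_i\ (x_i\in O), &\text{if $|O|$ is even},\\
x_*^3,& x_*x_i\ (x_i\notin O),& x_i\ (x_i\in O), &\text{if $|O|$ is odd},
\end{array}
\]
where $2\le i\le5$. Multiply each of them by a power of $x$ to get a monomial $g$ of degree $d-1$. All five are divisible by $x^\lambda$, with $\lambda$ as in Table~\ref{tab}. The monomial $g\cdot xyztw\cdot\eta^2\prod s_j\eta_j$ is $\Gamma$-invariant. It defines an integral linear function
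\[
p_g(v)=v(g\cdot xyztw)+\sum\gamma_j(v)+2v(\eta),\qquad p_g(e)=r+1 .
\]

\begin{slemma}\label{lem:positive}
Each $p_g$ is positive on $C\setminus0$. In particular, $C$ contains no line.
\end{slemma}
\begin{proof}
Let $v\in C$ be vertical. Then all $v(\eta_j)$ are non-negative, so $p_g(v)\ge0$. If $p_g(v)=0$, then $v(\eta)=\gamma_j(v)=0$ and $0\le h_b(v)=-\sum_{j\in b}v(\eta_j)$. Hence $v=0$.

Let $v$ be non-vertical. By \eqref{eq:eta} it is enough to show that
\begin{equation}\label{eq:need}
v(g\cdot xyztw)>\psi(v)+\psi_0(v).
\end{equation}
Suppose that $v(x)=0$. If $x^d\in\AAA_0$, then the right-hand side is zero. Otherwise $|O|=3$; let $\kappa$ be the least value of $v$ on $O$. If $f$ is odd, then $\psi,\psi_0\le\kappa$. If $f$ is even, then $\psi=0$ and $\psi_0\le2\kappa$. In both cases \eqref{eq:need} holds, since $v(xyztw)$ is positive and at least $3\kappa$.

Suppose that $v(x)>0$. Then $v(x_j)=0$ for some $j\ge2$. It is enough to find $m\in\AAA$ and $m'\in\AAA_0$ such that $mm'$ divides $x^\lambda yztw\cdot x_j^N$ for large $N$. Such a product $m\cdot m'$ is given in the column $x_j$ of Table~\ref{tab}. If only one monomial is shown, it is $m'$, and $m$ is a power of $x_j$. A dash means that both are powers of $x_j$.
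\end{proof}

Let $v_j\in C$ give weight $1$ to $s_j$ and weight $0$ to all other variables. For $i,j$ in the same block put $v_{ij}=e_i-v_i+v_j$. Call a representation $e=\sum c_vv$ by nonzero lattice points of $C$ \emph{optimal} if all $c_v>0$ and $\sum c_v=\nu(e)$.

\begin{slemma}\label{lem:optimal}
We have $r<\nu(e)<r+1$. If $c_v=1$ in an optimal representation, then $v$ is one of the vectors $v_j$, $v_{ij}$. If there are two blocks, then $v\ne v_{ij}$ for $i,j\in W$.
\end{slemma}
\begin{proof}
Let $[x_i]\in C$ give weight $1$ to $x_i$ only, and let $d_j$ be the degree of $s_j$. Since the grading is zero in $\tilde N_\RR$,
\[
e=\sum_i\frac{a_i}d\,[x_i]+\sum_{j<r}\frac{d_j}d\,v_j+\sum_{j<r}\Bigl(1-\frac{d_j}d\Bigr)e_j .
\]
Hence $\nu(e)\ge r+1/d$. Let $p\in\tilde M$ be positive on $C\setminus0$, with $p(e)=r+1$. For an optimal representation we get
\begin{equation}\label{eq:cert}
\sum c_v\,(p(v)-1)=r+1-\nu(e)<1 .
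\end{equation}
All summands are non-negative. So if $p(v)\ge2$ for some $v$ in the representation, then $c_v<1$ and $\nu(e)<r+1$.

Suppose that $p_g(v)=1$ for all five $g$. Their exponent vectors are affinely independent, so $v$ is vertical. Then $\sum\gamma_j(v)+2v(\eta)=1$, that is, $v(\eta)=0$ and exactly one $\gamma_j(v)$ is nonzero. The inequalities $h_b(v)\ge0$ now show that $v=v_j$ or $v=v_{ij}$. This proves the second assertion. These vectors have $v(\eta)=0$, so some other vector occurs in the representation. Hence $\nu(e)<r+1$.

Now let there be two blocks, and let $i\in W$. Take a monomial $g'$ of degree $a_5-1$ and sign $(-1)^{|O|}$. In family 19 one of $x^3$, $xy$, $t$ will do, and in family 59 we take $t$. Then
\[
p(v)=v(g'\cdot xyztw)+\sum\gamma_j(v)+v(\eta)+v(\eta_i)
\]
belongs to $\tilde M$, and $p(e)=r+1$. As before, $p$ is positive on nonzero vertical points of $C$. For the other points \eqref{eq:eta} gives
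\[
p(v)\ge v(xyztw)-\psi(v)-\min\{v(w),\,a_5v(x)\}.
\]
If $v(x)=0$, then the last two terms vanish. If $v(x)>0$, then we use $\psi(v)\le v(y)$. This holds because $\AAA$ contains a power of each coordinate, except for $t$ in family 59, where it contains $t^3y$. In both cases $p(v)>0$. Since $p(v_{ij})=2$, the last assertion follows from \eqref{eq:cert}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Only the fan remains to be constructed. Let $v\in C$ be a lattice point and let $b$ be a block. By changing only the weights of the $s_j$, $j\in b$, we can move the whole sum $\sum_{j\in b}\gamma_j(v)$ to any one index. This gives lattice points of $C$, and $v$ is their convex combination. Let $\WWW$ be the finite set of indecomposable lattice points of $C$ having at most one nonzero $\gamma_j$ in each block. We see that the maximum defining $\nu(a)$ is always attained using $\WWW$ alone.

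Among the representations of $a\in C$ by $\WWW$, first maximize $\sum c_v$. If there are two blocks, next maximize $c_{v_1}$. Finally maximize a fixed general linear function of the coefficients. The supports of the resulting representations form an admissible fan $\Sigma$. Let $\sigma$ be as in \ref{ss:cone}, and put $J=\{v\in\sigma\mid c_v=1\}$. If there are no blocks, then $J=\varnothing$ by Lemma~\ref{lem:optimal} and we are done.

\smallskip
\emph{Step 1.} Let $b$ be the only block, or the block different from $W$. Let $J_b\subset J$ consist of the vectors $v_j$ and $v_{ij}$ with indices in $b$. For such a vector $v$ we have $\gamma_j(v)=1=\gamma_j(e)$. So $\gamma_j$ vanishes on the other generators of $\sigma$. Thus different elements of $J_b$ have different indices $j$, and
\[
-\xi_v=E_j:=\sum_{v'\notin\sigma}\gamma_j(v')\,\xi_{v'} .
\]
By the definition of $\WWW$, the effective toric divisors $E_j$ on $V(\sigma)$ have pairwise no common components. Hence their product is an effective cycle. Let us show that it is not zero.

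Let $\omega\in\tilde N$ give weight $1$ to $s_j$ for $j\in b$, and weight $-n$ to $\eta$, where $n>|b|$. If there are two blocks, let it also give weight $n$ to $s_2$. All other weights are zero. Let $\sigma'\supset\sigma$ be the smallest cone containing $e+\epsilon\omega$, where $0<\epsilon\ll1$.

For $v\in J_b$ choose a second vertex $h$ with $h(v)=1$. Namely, take $h=h_b$ if $v=v_j$, and $h=m\eta_i$ with $m\in B_b$ if $v=v_{ij}$. Then $\gamma_j-h$ vanishes on $\sigma$ and is positive on $\omega$. So $\gamma_j(v'_j)>0$ for some $v'_j\in\sigma'\setminus\sigma$. The vectors $v'_j$ are distinct. Together with $\sigma$ they span a face of $\sigma'$, and its orbit closure $V'$ is a component of the cycle $\prod E_j$. This finishes the proof if $J=J_b$.

\smallskip
\emph{Step 2.} Suppose that $J\ne J_b$. By Lemma~\ref{lem:optimal} there are two blocks and $v_j\in J$ for some $j\in W$. The indices of $W$ can be permuted, and we have maximized $c_{v_1}$. So $c_{v_1}=1$. Since $h_W(v_j)=h_W(e)=1$ for all $j\in W$, we get $J=J_b\cup\{v_1\}$. As in Step~1, the class $-\xi_{v_1}$ is represented by each of the divisors
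\[
E_1=\sum_{v'\notin\sigma}\gamma_1(v')\,\xi_{v'},\qquad E'=\sum_{v'\notin\sigma}h_W(v')\,\xi_{v'} .
\]

We claim that no cone of $\Sigma$ has generators $v',v''\ne v_1$, possibly equal, with $\gamma_1(v')>0$ and $h_W(v'')>0$. Indeed, $\gamma_1$ and $h_W$ are the only vertices involving $s_1$. So $v'+v''-v_1$ would be a nonzero lattice point of $C$. Then $v'+v''$ would have a representation with $\sum c_v\ge2$ and $c_{v_1}>0$. This contradicts the choice of $\Sigma$. Hence $E_1$ and $E'$ are disjoint, and $E_1$ is nef.

The function $\gamma_1-h_W$ vanishes on $\sigma$ and on $\omega$. So a positive combination of its values on $\sigma'\setminus\sigma$ is zero. By the claim, both $\gamma_1$ and $h_W$ vanish on $\sigma'\setminus\sigma$. Therefore $\gamma_1-h_W$ is a non-trivial character of the torus of $V'$, and its divisor of zeros is $E_1|_{V'}$. Since $V'$ is projective, this divisor is not zero. As $E_1$ is nef and $\prod E_j$ is effective, the class $E_1\cdot\prod E_j$ has positive degree with respect to an ample divisor. Thus $\prod_{v\in J}\xi_v\ne0$.
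\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tau$ be an involution of $X$. By \ref{ss:inv}, either $X/\tau$ is a smooth quartic double solid, or $\tau$ appears in Table~\ref{tab}. In the first case $X/\tau$ is not rational by \cite{Vo}. In the second case it is not rational by Proposition~\ref{prop:cone}, Theorem~\ref{thm:toric} and Proposition~\ref{prop:model}.

A map $X\dashrightarrow\PP^3$ of degree $2$ would give a birational involution with rational quotient. By \cite{IM} and \cite{CP17} this involution would be biregular, which is impossible. Since $\irr(X)\in\{2,3\}$ by \cite{CP}, we conclude that $\irr(X)=3$.
\end{proof}

\end{document}
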